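\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{definition}[lem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\numberwithin{equation}{section}

\title{Strongly once-reinforced random walk in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In once-reinforced random walk on $\ZZ^d$, an edge has weight $1$ until it is first crossed and weight $1+a$ afterwards. Transience and convergence to Brownian motion were proved for small $a$ by Elboim and Kozma ($d\ge6$) and by Collevecchio and Tarr\`es ($d\ge4$). We prove both for $d\ge 4$ and all $a\le c\,d^{3/2}\sqrt{\log d}$, where $c>0$ is an absolute constant. This includes the regime $a\gg d$, in which the walk retraces almost every new step and is not a perturbation of simple random walk.

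The proof combines a first passage percolation estimate, which shows that the trace is close to a tree, with a multiscale induction whose exponents are uniform in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Once-reinforced random walk (ORRW) on $\ZZ^d$, introduced by Davis \cite{Davis}, starts at the origin and at each step crosses an incident edge chosen with probability proportional to its weight. The weight is $1+a$ if the edge has been crossed before, and $1$ otherwise. Elboim and Kozma \cite{EK} proved that for $d\ge6$ and sufficiently small $a$ the walk is transient and scales to Brownian motion. We show that these conclusions hold for reinforcement growing faster than the dimension.

\begin{thm}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Let $d\ge4$ and
\[
0\le a\le c_0\,d^{3/2}\sqrt{\log d}.
\]
Then ORRW $W$ on $\ZZ^d$ with reinforcement $a$ almost surely visits each vertex finitely often. Moreover, there is $\sigma=\sigma(d,a)>0$ such that $\{W(st)/\sqrt t\}_{s\ge0}$ converges weakly in $C[0,T]$, for every $T$, to $\sigma$ times a standard Brownian motion as $t\to\infty$.
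\end{thm}

The content of the theorem is the dependence on $d$. Our proof is self-contained for $d$ larger than an absolute constant. The finitely many remaining dimensions follow from \cite{CT26} by decreasing $c_0$.

\subsection{The critical reinforcement}
Sidoravicius conjectured that for $d\ge3$ the walk is transient for small $a$ and recurrent for large $a$. Theorem~\ref{thm:main} bounds the location of any such transition from below. The natural parameter is
\[
K:=\frac{1+a}{2d}.
\]
On entering a new vertex, the walk steps straight back with probability about $K/(K+1)$. So it resembles simple random walk at short times only when $K\ll1$, whereas the theorem allows $K$ of order $\sqrt{d\log d}$.

We expect this order to be the true one, for the following heuristic reason. On a regular tree the walk escapes for every $a$ \cite{DKL}, but only after growing a bush whose central vertices have degree of order $K$. In $\ZZ^d$, the expected number of other routes joining the two ends of a central edge of such a bush is roughly $(K/d)e^{cK^2/d}$. This stops being small when $K$ is of order $\sqrt{d\log d}$. We prove no upper bound on the transition, and the recurrence half of the conjecture remains open. We also do not treat $d=3$.

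\subsection{Previous work}
The closest results are \cite{EK} and its extension by Collevecchio and Tarr\`es \cite[Theorem 1.1]{CT26}. The latter gives, for each $d\ge4$, some $a(d)>0$ such that the conclusions of Theorem~\ref{thm:main} hold for $0\le a\le a(d)$. It also covers symmetric periodic lattices and bounds the Green function. Both papers start from a comparison with simple random walk, and give no quantitative range of $a$.

For arbitrary $a$, Bou-Rabee and Peres \cite{BP} proved that the range at time $t$ has size at least of order $t^{d/(d+1)}$, improving on \cite{CT25}. On trees the critical reinforcement is known \cite{CKS}. For recurrence on strips and cylinders see \cite{Sellke,Vervoort,KSS}.

\subsection{The method of proof}
Our goal is to show that long loops are rare. The walk then agrees, for a long time, with a walk of finite memory, which is a finite Markov chain.

The starting point (\S\ref{sec:tree}) is an analysis of the first $e^{CK}$ steps. There are many cycles by this time, so we cannot couple with the walk on a tree. We show instead that few cycles are attached to any one path. This lets us compare local times along paths, and it reduces the shape of the trace to first passage percolation. It follows that with probability $e^{-\delta CK}$, where $\delta$ is small, the walk does not return to its starting point.

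To pass to longer times (\S\ref{sec:stretch}) we look for \emph{stretches}: long pieces of the walk which avoid their past and whose displacements have large entropy. A long loop must undo a stretch. The entropy makes it unlikely that the walk jumps back over a part of the stretch. Otherwise the walk creeps back along it, and we show that it then gets many chances to escape. At the first two scales (\S\ref{sec:base}) these chances come from the expansion of small subsets of $\ZZ^d$. At later scales (\S\ref{sec:step}) they come from narrow places in the stretch, which we call necks.

\subsection{Comparison with \cite{EK}}
The use of a multiscale induction comes from Elboim and Sly \cite{ES} and from \cite{EK}. Our Lemma~\ref{lem:cap} is a version of the capacity--volume bound of \cite{EK}, with the same last exit argument, and Lemma~\ref{lem:cone} plays the role of their estimate on escaping into a ball. Stretches and necks replace their relaxed times and demons. The largest difference is the induction base, which is immediate for small $a$ and takes up half of this paper.

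The continuous time construction in \S\ref{sec:tree} is that of \cite{CT25,CT26}. Martingales built from electrical networks, with corrections at first crossings, were used for ORRW in \cite{Vervoort,KSS}.

\subsection{Preliminaries}
From now on $d$ is larger than an absolute constant and $a$ is as in Theorem~\ref{thm:main}. The constants $C,c>0$ do \emph{not} depend on $d$. The notation $o(1)$ refers to $d\to\infty$, uniformly in $a$ and in the scale. We write $|x|$ for the $\ell^1$ norm and $\|x\|$ for the Euclidean norm. Distances are Euclidean unless stated otherwise. We let $Q$ be the transition operator of simple random walk, with kernels written as $Q^m(x)$ and $e^{tQ}(x)$.

For a path $\gamma$, $\gamma[s,t]$ denotes a part of the path or its set of vertices. A \emph{loop} of length $t-s$ is a pair of times $s<t$ with $\gamma(s)=\gamma(t)$.

Given the past, each possible step has probability between $1/(2d(1+a))\ge d^{-3}$ and $K$. Suppose the past is a path $\omega$ ending at $y$, and let $\gamma$ be a path from $0$ of length $t$ such that $y+\gamma[1,t]$ avoids $\omega$. Only the first step feels the past, so
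\begin{equation}\label{eq:fresh}
\PP(\text{the next $t$ steps are those of }\gamma\mid\omega)=\kappa\,\PP(W[0,t]=\gamma),\qquad \kappa=\kappa(\omega)\in[d^{-2},1].
\end{equation}
If $t\ge2$, this stays true when the last vertex is allowed to lie in $\omega$.

Besides Chernoff's bound and the martingale functional central limit theorem \cite{HH}, we use the following standard results.
\begin{itemize}
\item \emph{Freedman's inequality} (see \cite{vdG}). If $\cM$ is a martingale from $0$ with jumps bounded by $1$, then $\PP(\exists t:|\cM_t|\ge x,\ \langle \cM\rangle_t\le v)\le2e^{-x^2/(2v+2x)}$.
\item \emph{The Littlewood--Offord bound} \cite{Erdos}. If $N$ of the numbers $x_i$ exceed $h$ in absolute value, then $\sum\pm x_i$, with independent fair signs, lies in a given interval of length $h$ with probability at most $C/\sqrt N$.
\item \emph{The local lemma} \cite{AS}. If events $E_i$ have a dependency graph and $\PP(E_i)\le x_i\prod_{j\sim i}(1-x_j)$ with $x_i\in[0,1)$, then $\PP(\bigcap E_i^c)\ge\prod(1-x_i)$.
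\end{itemize}

\section{Setting up the induction}

\subsection{Finite memory and cones}
Let $S^M$ be the walk in which only the edges crossed during the last $M$ steps are reinforced. Its \emph{state}, the sequence of its last $M$ steps (or fewer, at the start), is a finite Markov chain. We always put $S^M(0)=0$, and the initial state is empty unless stated otherwise. The walks $W$ and $S^M$ give the same probability to any path without loops of length at least $M$. Also, \eqref{eq:fresh} holds for $S^M$, with $\omega$ the remembered path.

\begin{definition}
Let $r\ge M\ge d^{10}$. We say that $S^M$ is $r$-mixing if, from any two initial states, the laws of the state at time $r$ are within $1/2$ in total variation. We then put $\sigma(M)^2=\lim_t\EE[S^M(t)_1^2]/t$. We say that $S^M$ is $r$-regular if in addition $\sigma(M)^2\ge1/r$.
\end{definition}

A \emph{cone} is one of the following subsets of $\ZZ^d$, or its image under a lattice symmetry:
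\[
\mathbb H_v=\{x:x\cdot v\ge d^{-1/2}\}\quad(\|v\|=1),\qquad \mathcal C=\{x:x_1>x_2\ge0\}.
\]
The \emph{height} of $x$ is $x\cdot v$ in the first case and $\min(x_2,x_1-x_2)$ in the second. It is superadditive and $\sqrt2$-Lipschitz, and points of height at least $1$ belong to the cone. The next lemma is proved in the appendix.

\begin{lem}\label{lem:chain}
Let $S=S^M$ be $r$-mixing and put $\sigma=\sigma(M)$. In \textup{(b)--(d)} assume that $S$ is $r$-regular.
\begin{enumerate}
\item[(a)] $|\EE[S(t)_1^2]-\sigma^2t|\le Cr^2$ for all $t$.
\item[(b)] If $r\to\infty$ and $t\ge r^8$, then the orthogonal projection of $S(t\,\cdot)/(\sigma\sqrt t)$ to a subspace of fixed dimension converges to standard Brownian motion. This is uniform in $d$, $a$, $M$, the subspace and the initial state.
\item[(c)] Let $k\ge r$ and $t'-t\ge k^{12}$. Let $F$ be a set of at most $N$ points, determined by the steps outside $(t,t']$. Then $S(t')-S(t)$ is within $\ell^\infty$ distance $k^4$ of $F$ with probability at most $Nk^{-d/3}$.
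\item[(d)] There is an absolute integer $C_0\ge1$ as follows. Let $x$ have height at least $r^5$ in a cone and let $t\ge r^{10}$. From any state, with probability at least $t^{-C_0}$, the path $x+S[0,t]$ stays in the cone and ends at height at least $t^{2/5}$.
\end{enumerate}
\end{lem}

\subsection{The scales}
We fix
\[
\beta=10^{-4},\quad\delta=10^{-8},\quad C_1=4C_0,\quad C_2=4C_1+300,\quad\epsilon=\frac{\beta}{1000C_1C_2},\quad A=\Big\lceil\frac{10^4C_2}\epsilon\Big\rceil.
\]
Let $A_0$ be an absolute constant, large enough for \S\ref{sec:tree}, and put $A_1=4AA_0/\delta$. After these choices we take $c_0$ small and then $d$ large. An integer $H$ is \emph{admissible} if
\[
A_0(K+\log^2d)\le\log H\le A_1(K+\log^2d).
\]
Let $M_0$ be the $1000$th power of an integer, with $\log M_0/(K+\log^2d)\in[A_0/\delta,2A_0/\delta]$. Put
\[
M_1=M_0^A,\qquad M_{j+1}=M_j^{\lfloor\epsilon d\rfloor}\ (j\ge1),\qquad r_j=M_j^{C_2},\qquad q=M_0^{-d^{2/3}}.
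\]

\subsection{The inductive assumptions}
The assumptions at level $j$ are the following.

\smallskip
\noindent\textbf{(H1) No long loops.} For every $T$, the probability that $W[0,T]$ has a loop of length at least $M_j$ is at most $T^3M_j^{-\beta d}$.

\smallskip
\noindent\textbf{(H2) Regularity.} $S^{M_j}$ is $r_j$-regular.

\smallskip
Under (H1), the laws of $W$, $S^{M_j}$ and $S^{M_{j+1}}$ up to time $r_{j+1}^{100}$ differ in total variation by at most
\begin{equation}\label{eq:error}
M_j^{-\beta d/2}=o\big(q\,r_{j+1}^{-200C_1}\big).
\end{equation}

\begin{thm}[Base]\label{thm:base}
\textup{(H1)} and \textup{(H2)} hold at levels $0$ and $1$. Moreover, for every cone, with probability at least $q$ the walk $W$ reaches height $r_0^5$ within $r_0^{14}$ steps, staying in the cone from time $1$ until then.
\end{thm}

\begin{thm}[Step]\label{thm:step}
Let $j\ge1$. If \textup{(H1)} and \textup{(H2)} hold at levels $0,\dots,j$, then they hold at level $j+1$.
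\end{thm}

\section{Stretches}\label{sec:stretch}

This section gives the criterion for (H1) that we use in both the base and the step. Let $k\ge d^{10}$ be an integer and put
\[
L=k^{1000},\qquad w=k^{12},\qquad D=k^{60},\qquad J=D/w.
\]
For a path $\gamma$ of length $D$ from $0$, let $\Delta_i(\gamma)=\gamma(iw)-\gamma((i-1)w)$. Call $\gamma$ \emph{spread} if, for each $1\le i\le J$,
\[
\PP\big(\Delta_i(W)=\Delta_i(\gamma)\ \big|\ W[0,D]\text{ and }\gamma\text{ have the same steps outside }((i-1)w,iw]\big)\le k^{-d/4}.
\]
Given the outside steps, at most $k^{d/4}$ values of $\Delta_i$ violate this inequality. So if $S^M$ is $r$-regular with $r\le k$, Lemma~\ref{lem:chain}(c) gives
\begin{equation}\label{eq:spread}
\PP(W[0,D]\text{ is not spread})\le\PP(W[0,D]\text{ has a loop of length}\ge M)+Jk^{-d/12}.
\end{equation}

Fix a family $\cG$ of spread paths. A \emph{stretch} starts at time $t$ if $W[t,t+D]-W(t)\in\cG$ and $W(t,t+D]$ avoids $W[0,t]$.

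\begin{definition}[Open times]
A time $t$ is open for a path $\omega$ if, given $W[0,t]=\omega[0,t]$, the following has probability at least $1/k$: a stretch starts at some $t'\in[t,t+k]$, and $W(t',t'+L]$ avoids $W[0,t']$.
\end{definition}

\begin{definition}[Creeping]
Let $\gamma\in\cG$, let $Z$ be a path from $\gamma(D)$, and let $\tau_i$ be the first time $Z$ visits $\gamma[0,iw]$. We say that $Z$ creeps if $\tau_1\le L$ and, for all $2\le i\le J$, the set $Z[0,\tau_i]$ is at distance more than $k^{1/9}$ from $\gamma[0,(i-1)w]$.
\end{definition}

If $Z$ creeps then $0=\tau_J<\dots<\tau_1$. Open times of $Z$ always refer to the path $\gamma$ followed by $Z$.

\begin{prop}\label{prop:crit}
Suppose that the following two deterministic statements hold.
\begin{enumerate}
\item[(S1)] If $\gamma\in\cG$ and $Z$ creeps, then at least $k^4$ of the intervals $(\tau_i,\tau_{i-1}]$ contain an open time.
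\item[(S2)] Every path of length at most $L$ with at least $L^{1/5}$ distinct vertices has at least $L^{1/6}$ open times.
\end{enumerate}
Then for every $T$, the probability that $W[0,T]$ has a loop of length at least $L$ is at most $T^3L^{-\beta d}$.
\end{prop}

\begin{proof}
We may assume $T\ge L$. Generate the steps of $W$ from independent uniform variables by a translation invariant rule. Suppose a stretch $\gamma$ starts at time $t\le T$, and translate so that $W(t)=0$. For $0\le i\le J$, let $Z^i$ be the walk from $\gamma(D)$ which initially has only the edges of $\gamma[iw,D]$ reinforced, and which uses the uniform variables after time $t+D$. Then $W(t+D+\cdot)$ agrees with $Z^i$ up to and including its first visit to $W[0,t+iw]$. Likewise $Z^0$ agrees with $Z^i$ up to time $\tau_i$. We exclude three kinds of events.

\emph{Jumping.} For $i\ge1$, consider the event that a stretch starts at $t$ and $Z^i[0,T]$ comes within distance $k^{1/9}$ of $W[0,t+(i-1)w]$. Fix $W[0,t]$, the steps of $\gamma$ outside $((i-1)w,iw]$, and the later uniform variables. These determine both sets up to a relative translation by $\Delta_i(\gamma)$. So the event confines $\Delta_i(\gamma)$ to at most $4T^2(3k^{1/9})^d$ values. By \eqref{eq:fresh}, and since $\gamma$ is spread, its probability is at most $4T^2k^{-d/8}$.

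\emph{Creeping.} The walk $Z^0$ has the law of the continuation of $W$ given $W[0,D]=\gamma$. Wait for an open time, then for a visit to $\gamma$ more than $k$ steps later, and repeat. Each round is completed by time $L$ with conditional probability at most $1-1/k$. If $Z^0$ creeps, then by (S1) at least $k^4/(k+3)-1\ge k^2$ rounds are completed. Hence creeping has probability at most $e^{-k}$.

\emph{No new stretch.} Suppose the graph of crossed edges has at most $N=L^{1/5}$ vertices. Until it crosses a new edge, the walk is simple random walk on this connected graph, whose expected hitting times are at most $2dN^2$. A new edge is therefore crossed in expected time at most $3d^4N^2$. The number of vertices exceeds $N$ in expected time at most $6d^5N^3\le L^{0.7}$, from any history. So $\gamma$ followed by $Z^0[0,L/2]$ has at least $N$ vertices, except with probability $e^{-k}$. By (S2) we can then choose, greedily, $k^2$ open times of $Z^0$ more than $k+D$ apart. Thus, except with probability $2e^{-k}$, a stretch for the path $\gamma$ followed by $Z^0$ starts within the first $L/2+k$ steps of $Z^0$. The same argument gives a first stretch for $W$.

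Summing over $t$ and $i$, these events have total probability at most $T^3k^{-d/10}=T^3L^{-\beta d}$. Suppose none of them occurs, and consider a stretch starting at $t\le T$. As there is no jump, $\tau_1\le L$ would mean that $Z^0$ creeps. So $\tau_1>L$, and $Z^0=Z^1$ up to time $L$. Since $Z^1$ avoids $W[0,t]$, the walk $W$ follows $Z^0$ for these $L$ steps and avoids $W[0,t+w]$. In particular, the new stretch of $Z^0$ is a stretch of $W$. Therefore a stretch starts in every subinterval of $[0,T]$ of length $0.6L$.

Suppose $(t',t'')$ is a loop of length at least $L$ with $t''\le T$ minimal. Take a stretch starting at $t\in[t',t'+0.6L]$. During $[t+D,t'')$ the walk avoids $W[0,t+w]$: for the first $L$ steps by the previous paragraph, and later by the minimality of $t''$. So it follows $Z^1$ up to time $t''$, when it visits $W[0,t]$. This is a jump, a contradiction.
\end{proof}

\section{The tree-like regime}\label{sec:tree}

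Fix an admissible $H$ and put $s=\log H$ and $n=1000\lceil s\rceil$. Let $u=\lceil(n/K)^2\rceil$ if $K\ge d^{-1/1000}$, and $u=n$ otherwise. Put
\[
b=un,\qquad\Lambda=bK.
\]
Then
\begin{equation}\label{eq:par}
u\ge A_0,\qquad n\ge\log^2d,\qquad u^{300}n^2\le d\log d .
\end{equation}
To check the last inequality, note that if $K\ge\log^2d$ then $u$ and $n/K$ are bounded in terms of $A_1$, while $K\le c_0\sqrt{d\log d}$. This determines $c_0$. If $K<\log^2d$, then $n\le C\log^2d$ and $u\le d^{0.002+o(1)}$. By \eqref{eq:par} we have $u\le d^{1/300}$, and Lemma~\ref{lem:srw} applies with any $t,m\le6u^{100}b$.

We run the walk in continuous time. Let $\lambda=1/(1+a)$, so that $2d\lambda=1/K$. Give the edges independent exponential \emph{delays} of rate $\lambda$. An edge is first crossed when the total time spent at its endpoints reaches its delay, and afterwards it is crossed at rate $1$. The resulting process $X$ has jump chain $W$. Let $\ell_t(x)$ be the time spent at $x$ up to time $t$.

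The \emph{trace} is the graph of crossed edges. The edges through which vertices are first entered form the \emph{tree}, rooted at $0$. Every other edge of the trace closes a \emph{fundamental cycle} with the tree. A path in the tree is \emph{descending} if it moves away from the root.

The delay of a path is the sum of the delays of its edges. A self-avoiding path is \emph{light} if it has at most $n$ edges and delay at most $2\Lambda$. Finally, put $\varphi(x)=d^{-|x|/10}$, and call a set $B$ \emph{thin} if $\sum_{x\in B}\varphi(x-y)\le H^\delta$ for all $y\in B$.

\begin{prop}\label{prop:tree}
With probability at least $1-H^{-12}$, the following hold at the time of the $H$th jump.
\begin{enumerate}
\item[(i)] All local times are smaller than $\Lambda$.
\item[(ii)] Every descending path with at most $n$ edges is light.
\item[(iii)] Visited vertices that are adjacent in $\ZZ^d$ are at tree distance less than $n$.
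\item[(iv)] $W[0,H]$ is thin.
\end{enumerate}
Further, for each $x$, the probability that $x\in W[0,H]$ and no light path joins $0$ to $x$ is at most $H^{-11}$.
\end{prop}

We use two counting facts. First, $j$ given edges have total delay at most $y$ with probability at most $(\lambda y)^j/j!$. So the expected number of self-avoiding paths from $0$ to $x$ with delay at most $tK$ is at most $e^{tQ}(x)$. The expected number of light paths from $0$ is at most $\sum_{j\le n}(2b)^j/j!\le(2eu)^n$.

Second, call a finite set of edges \emph{touched} if one of its endpoints lies in $W[0,H]$. This event is independent of the delays of these edges. Hence, if $F$ is a set of edges with $v$ endpoints and $\mathcal E$ is a condition on their delays, then
\begin{equation}\label{eq:anchor}
\EE\,\#\{\text{touched translates of $F$ satisfying }\mathcal E\}\le(H+1)\,v\,\PP(\mathcal E).
\end{equation}

\subsection{Cycles attached to a path}
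An \emph{ear} of a subgraph of $\ZZ^d$ is a self-avoiding path with at most $n$ edges which joins two distinct vertices of the subgraph and shares no other vertex and no edge with it. Let $\gamma$ be a path in a finite subgraph $\Gamma$. Its \emph{hull} in $\Gamma$ is obtained by repeatedly attaching ears that lie in $\Gamma$ and have delay at most $6\Lambda$, until none is left.

We do this in a fixed order. Keep a list of all pairs of vertices of the current graph, appending new pairs at the end by a translation invariant rule. Always use the first pair that has an available ear. A pair with no available ear never acquires one, so we only move forward in the list.

\begin{lem}\label{lem:hull}
With probability at least $1-H^{-20}$, every touched light path $\gamma$ has the following properties. At most $n/40$ of its edges are parallel to an earlier edge of $\gamma$. Its hull in any $\Gamma$ has at most $n/20$ edges outside $\gamma$.
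\end{lem}

\begin{proof}
The proportion of paths of a given length at most $n$ violating the first property is at most $2^n(n/d)^{n/40}\le(2u^{-7})^n$. By \eqref{eq:anchor}, the failure probability is at most $(H+1)(n+1)(4eu^{-6})^n$.

For the second property, fix $\gamma$. Consider all sequences of ears in $\ZZ^d$ that move forward in the list, stopped when their total length first exceeds $n/20$. The resulting graphs have at most $3n$ vertices. Give an ear of length $j$ the mass $(6\lambda\Lambda u^{100})^j/j!$. The ears joining $x$ and $y$ have total mass at most $\mu_{xy}:=e^{6u^{100}bQ}(x-y)$. By Lemma~\ref{lem:srw}(a),(d), on any set of at most $3n$ vertices,
\[
\mu_{xy}\le d^{-0.48},\qquad\sum_{\{x,y\}}\mu_{xy}\le3n\log_2(3n)\,d^{-0.48}+9n^2d^{-0.97}\le n/2.
\]
Consider a random procedure which, at the current pair, attaches each possible ear with probability equal to its mass, and with the remaining probability moves to the next pair. It begins with a given stopped sequence with probability at least $e^{-n}$ times the product of the masses. These events are disjoint, so the products of masses sum to at most $e^n$.

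The ears are edge-disjoint from each other and from $\gamma$. The probability that they all have delay at most $6\Lambda$ is at most $u^{-5n}$ times the product of their masses. By \eqref{eq:anchor}, the failure probability is at most $3n(H+1)(2e^2u^{-4})^n$. Both bounds are below $H^{-21}$.
\end{proof}

\subsection{Local times along a path}
Let $\gamma$ be a self-avoiding path from $x$ with at most $n$ edges. From the first visit to $x$ on, its \emph{tip} is the end of the longest initial segment of $\gamma$ contained in the trace. Let $U_t$ be the total time $X$ has spent at the current tip. Let $h_t$ be the potential of the unit current from the tip to $x$ in the trace, with unit conductances and $h_t(x)=0$. Then $0\le h_t\le n$, and $h_t$ changes by at most $1$ across each edge of the trace. Its Laplacian is $\mathbf 1_x-\mathbf 1_{\rm tip}$. Therefore
\begin{equation}\label{eq:mart}
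h_t(X_t)=\ell_t(x)-U_t+\cM_t+I_t .
\end{equation}
Here $\cM$ is the compensated sum of the increments at jumps along previously crossed edges, and $I$ is the sum of the increments of $h_t(X_t)$ at first crossings. The process $\cM$ is a martingale even conditionally on all the delays.

\begin{lem}\label{lem:mart}
Let $K\ge d^{-1/1000}$. With probability at least $1-H^{-20}$ the following hold.
\begin{enumerate}
\item[(a)] For every touched light path, $|\cM_t|<\Lambda/8$ as long as $\langle\cM\rangle_t\le4n\Lambda$.
\item[(b)] Every $x\in W[0,H]$ is joined to more than $H+1$ vertices by light paths of delay at most $\Lambda/2$.
\end{enumerate}
\end{lem}

\begin{proof}
In this case $\Lambda\ge\sqrt u\,n^2$. Given that a path is touched and light, Freedman's inequality bounds the probability that (a) fails for it by $2e^{-\sqrt u\,n/600}$. The expected number of touched light paths is at most $(H+1)(n+1)(2eu)^n$. Since $u$ is large, this proves (a).

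For (b), put $t_1=t_2=\Lambda/8$ and $t_i=16K$ for $3\le i\le n$, so that $\sum t_i\le\Lambda/2$. Let $V_0=\{x\}$. Let $V_i$ consist of the vertices reached from $V_{i-1}$ by a step in a positive coordinate direction with delay at most $t_i$. A vertex with $j\ge1$ incoming edges from $V_{i-1}$ has $j\le i$, and it belongs to $V_i$ with probability $1-e^{-j\lambda t_i}\ge j\lambda t_i/2$. So, given $V_{i-1}$, the size of $V_i$ is a sum of independent indicators with mean at least $|V_{i-1}|t_i/(4K)$.

If $|V_i|\ge|V_{i-1}|t_i/(8K)$ for every $i$, then $|V_n|\ge2^n>H+1$. By Chernoff's bound, this fails at $i=1$ with probability at most $e^{-b/256}$, and first fails at a later $i$ with probability at most $ne^{-cb^2}$. Apply \eqref{eq:anchor} to the first event with $v=d+1$, and to the second with $v\le(d+1)^n$. Since $b^2\ge n\log^2d$, this proves (b).
\end{proof}

\subsection{Bridges}
Call a pair $(z,z')$ \emph{separated} if the following holds at some time up to the $H$th jump. The trace has a bridge, first crossed from $y$ to $y'$, with $z$ on the side of $y'$ and $z'$ on the side of $y$. Moreover, $z-y'$ has at least $n/5$ nonzero coordinates orthogonal to the bridge.

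\begin{lem}\label{lem:bridge}
The expected sum of $\varphi(z-z')$ over separated pairs is at most $H^{-70}$. A given vertex is the first member of a separated pair with probability at most $H^{-70}$.
\end{lem}

\begin{proof}
Fix $t\le H$, and suppose step $t$ goes from $y$ to a new vertex $y'$. Take two copies of $\ZZ^d$, delete the edge $\{y,y'\}$ from both, and join $y$ in the first copy to $y'$ in the second. Place the past in the first copy and continue as ORRW on this graph from the second $y'$. Its projection can be coupled to agree with $W$ for as long as $\{y,y'\}$ is a bridge of the trace of $W$.

The law of the new walk is invariant under reflections of the second copy about $y'$ in the $d-1$ orthogonal coordinates. Apply a uniformly random such reflection. In each of these coordinates in which $z$ differs from $y'$, the image of $z$ differs from $z'$ with probability at least $1/2$, independently. So a pair satisfying the support condition contributes at most $(2/3)^{n/5}\le H^{-80}$ in expectation. Sum over $t$ and over at most $(H+1)^2$ pairs. The same argument with a fixed vertex in place of $z'$ gives the second claim.
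\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Assume the event of Lemma~\ref{lem:hull}, and that the sum in Lemma~\ref{lem:bridge} is at most $1/H$. Call a fundamental cycle \emph{long} if it has more than $n$ edges.

We will use the following observation. Consider a trace with no long cycle, in which (ii) holds and all local times are at most $\Lambda$. A fundamental cycle consists of two descending paths and one more edge, so its delay is at most $6\Lambda$. Consequently,
\begin{equation}\label{eq:closed}
\text{a fundamental cycle that shares an edge with a hull is contained in that hull,}
\end{equation}
since otherwise one of its arcs would be an available ear.

\emph{Step 1: \textup{(i)} and \textup{(ii)} hold until a long cycle is closed, if $K\ge d^{-1/1000}$.} Assume also the event of Lemma~\ref{lem:mart}. Stop at the $H$th jump, or just before a long cycle is closed, or when a local time reaches $\Lambda$, or when $|U_t-\ell_t(x)|$ reaches $\Lambda/4$ for some light path from some $x$, whichever comes first. The last two quantities are continuous in $t$.

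Extend a light descending path by one descending edge. The delay of the extension equals the value of $U$ for the shorter path at the time the last vertex is discovered, so it is at most $5\Lambda/4$. By induction, (ii) holds up to the stopping time, and hence so does \eqref{eq:closed}.

Take a light path from a visited vertex. Let $F$ be the hull, in the stopped trace, of its segment up to the final tip. It has at most $2n$ edges. All the currents defining $h_t$ are supported on $F$. Indeed, the unit current in the part of $F$ present at time $t$, extended by zero, satisfies Kirchhoff's cycle law on every fundamental cycle by \eqref{eq:closed}. It follows that $\langle\cM\rangle_t\le2n\cdot2\Lambda$. It also follows that first crossings of edges outside $F$ do not contribute to $I$, so $|I_t|\le2n^2$. Now \eqref{eq:mart} gives
\[
|U_t-\ell_t(x)|\le\Lambda/8+3n^2<\Lambda/4.
\]
Finally, suppose $\ell_t(x)=\Lambda$. For a path not yet contained in the trace, $U_t$ is at most its delay. So every light path from $x$ of delay at most $\Lambda/2$ is contained in the trace. Then more than $H+1$ vertices have been visited, which is impossible. Thus the last two stopping conditions do not occur.

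\emph{Step 2: the same, if $K<d^{-1/1000}$.} Each possible step has probability at most $K$, and the holding times are dominated by exponential variables of mean $K$. Here $n\le C\log^2d$ and $\Lambda=n^2K$. So, except with probability $H^{-20}$, the following hold up to the $H$th jump. Among any $j\in[n,5n]$ consecutive steps, at most $j/20$ are parallel to an earlier one of them. Any $5n+1$ consecutive holding times sum to less than $\Lambda$. In particular, no loop has length in $[n,5n]$.

Suppose no loop longer than $5n$ has occurred so far. Among any $5n$ consecutive steps, at least $2n$ of the middle $3n$ are parallel to none of the others. These lie in no loop, so each is a bridge separating the earlier vertices from the later ones. Hence vertices visited at least $5n$ steps apart are at tree distance at least $2n$. The first loop longer than $5n$ therefore produces a long cycle. Before that, all visits to a vertex take place within $n$ steps, and a descending path with at most $n$ edges is created within $5n$ steps. This gives (i) and (ii).

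\emph{Step 3: no long cycle is closed.} Consider the trace at any time before a long cycle is closed. Let $z,z'$ be at tree distance at least $n$. One of them, say $z$, is at least $n/2$ generations below their last common ancestor. Let $\gamma$ be the descending path with $n/2$ edges ending at $z$. It is light.

Call an edge of $\gamma$ single if no other edge of $\gamma$ is parallel to it. All but $n/20$ edges are single. A single edge that is not a bridge lies on a fundamental cycle. That cycle contains another edge parallel to it, which by \eqref{eq:closed} is in the hull of $\gamma$ but not in $\gamma$. So at most $n/20$ single edges are not bridges. Thus one of the first $n/4$ edges of $\gamma$ is a single bridge, and at least $n/5$ single edges follow it. The pair $(z,z')$ is therefore separated. Hence $\varphi(z-z')\le1/H$, and $z,z'$ are not adjacent. This shows that no long cycle is closed, and proves (i)--(iii).

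If $x$ is visited and no light path joins it to $0$, then by (ii) its depth in the tree exceeds $n$. So $(x,0)$ is separated, and Lemma~\ref{lem:bridge} gives the last assertion of the proposition.

\emph{Step 4: thinness.} Pairs at tree distance at least $n$ contribute at most $1/H$. Let $N_y$ be the sum of $\varphi(x-y)$ over $x$ at tree distance less than $n$ from $y$, and let $p=\lceil40/\delta\rceil$. A $p$-tuple $x_1,\dots,x_p$ of such vertices determines $p$ edge-disjoint tree paths, possibly trivial. The $i$th starts at $y$ or on an earlier path, and ends at $x_i$. By (ii), each has delay at most $4\Lambda$. Using \eqref{eq:anchor} and Lemma~\ref{lem:srw}(c),
\[
\EE\Big[\mathbf 1_{\rm(ii)}\sum_{y\in W[0,H]}N_y^p\Big]\le(H+1)(pn+1)^{p+1}\big(d^{0.01}e^{8bd^{-0.1}}\big)^p=H^{1+o(1)}.
\]
By Markov's inequality, all $N_y$ are at most $H^\delta/2$, except with probability $H^{-20}$.
\end{proof}

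\subsection{The probability of not returning}
Let $\zeta$ be a simple random walk independent of $W$. Let $\cN_m$ be the event that $\zeta(m)+W[1,H]$ avoids $\zeta[0,m]$.

\begin{lem}\label{lem:escape}
For every $m\le s$ we have $\PP(\cN_m)\ge H^{-\delta}$.
\end{lem}

\begin{proof}
Reindex and translate $\zeta$ so that it runs over $[-m,0]$ and ends at $0$. Extend it by $b$ further independent steps. Let $X^1,\dots,X^b$ be independent copies of $X$. For $1\le i\le b$, let $R_i$ be the range of the first $H$ jumps of $X^i$, translated by $\zeta(i)$. For $i\le0$, let $R_i=\{\zeta(i)\}$.

We first show that these sets are pairwise disjoint with probability $H^{-o(1)}$. Let $R_i'\subseteq R_i$ consist of the points joined to $\zeta(i)$ by a path that is light for $X^i$, with $R_i'=R_i$ for $i\le0$. By Proposition~\ref{prop:tree}, an intersection involving some $R_i\setminus R_i'$ has probability at most $H^{-9}$. By Lemma~\ref{lem:srw}(b),
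\[
\PP(R_i'\cap R_{i+j}'\ne\emptyset)\le Q^je^{4bQ}(0)\le d^{-j/5}.
\]
This event is independent of the collection of those whose index intervals are disjoint from $[i,i+j]$. The local lemma applies with the weights $d^{-j/6}$, because the intervals meeting $[i,i+j]$ have total weight $o(1)\cdot j$. It gives the lower bound $\exp(-Cbd^{-1/6})=H^{-o(1)}$.

Next let $Y$ be an independent walk on $\{0,\dots,b\}$, started at $0$, which crosses old edges at rate $1$ and the new edge at rate $1/K$. When its maximum is $i$ and it sits at $i$, it starts an excursion that reaches $0$ at rate $1/i$. So the probability that it spends time $\Lambda$ at $b$ before returning to $0$ is
\[
e^{-\Lambda/b}\prod_{i=1}^{b-1}\frac i{i+K}\ \ge\ \exp\big(-2K-K\log(1+b/K)\big)\ \ge\ H^{-\delta/2}.
\]
For the last inequality, if $K\ge d^{-1/1000}$ use $b/K\le2(n/K)^3$ and $n/K\ge A_0$, with $A_0$ large. Otherwise the exponent is $o(1)$.

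Attach $b$ disjoint copies of $\ZZ^d$, by their origins, to the vertices $1,\dots,b$ of this path. Define a walk on the resulting graph as follows. While it is at vertex $i$ of the path, $Y$ runs. For $i\ge1$, so does $X^i$, provided that $i=b$ or $Y$ has already visited $i+1$. While $X^i$ is away from its origin, only $X^i$ runs. By independence and Proposition~\ref{prop:tree}(i) for $X^b$, with probability at least $H^{-\delta}$ the sets $R_i$ are disjoint and this walk makes $H$ jumps without returning to $0$.

Map the $i$th copy to $\ZZ^d$ by translating by $\zeta(i)$. On the above event, the image is a path of length $H$ that avoids $\zeta[-m,0]$ after time $0$. Each such path arises from only one trajectory on the glued graph, since $\zeta(i+1)$ is the first new vertex entered from $\zeta(i)$. Reveal each step of $\zeta[0,b]$ when $Y$ first crosses the corresponding edge. Then every move has the same rate, $1$ or $\lambda$, as its image has for $X$, and the total jump rate is at least that of $X$. So each image path is at least as likely under $W$, and the lemma follows.
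\end{proof}

\section{The induction base}\label{sec:base}

Let $H$ be admissible and $1\le m\le s$. Put $f(x)=\PP(x\in\zeta(m)+W[0,H])$. By Proposition~\ref{prop:tree},
\begin{equation}\label{eq:f}
f(x)\le Q^me^{2bQ}(x)+H^{-11}\le d^{-m/10}\varphi(x)^2+H^{-11}.
\end{equation}
The second inequality is the geometric mean of the bounds in Lemma~\ref{lem:srw}(a),(b), using $Q^m\le e^{bQ}$.

Given a past $\omega$ ending at $y$, call an outcome of $(\zeta[0,m],W[0,H])$ \emph{successful} if $\cN_m$ holds and $y+\zeta(m)+W[0,H]$ avoids $\omega$. By Lemma~\ref{lem:escape},
\begin{equation}\label{eq:success}
\PP(\text{successful})\ge H^{-\delta}-\sum_{x\in\omega}f(x-y).
\end{equation}
By \eqref{eq:fresh}, the real walk continues with the steps of a given successful outcome with probability at least $d^{-2m-2}$ times the probability of that outcome.

We use two values of $m$. A \emph{long trial} has $m=\lceil100s/\log d\rceil$, so that $f\le2H^{-10}$ and $d^{-2m-2}\ge H^{-201}$. A \emph{short trial} has $m=\lceil30\delta s/\log d\rceil$, so that $d^{-m/10}\le H^{-3\delta}$ and $d^{-2m-2}\ge H^{-61\delta}$.

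\subsection{Regularity}

\begin{lem}\label{lem:reg}
If $M$ is admissible then $S^M$ is $M^{204}$-regular. In particular, \textup{(H2)} holds at levels $0$ and $1$.
\end{lem}

\begin{proof}
Use a long trial with $H=M$. For any two states, it is successful for both with probability at least $M^{-\delta}/2$. So the two laws of the next $m+M$ steps have a common part of mass at least $M^{-202}$. Repeating gives the mixing bound.

Apply this to the two states obtained from a given state by a step $e_1$ and by a step $-e_1$. It shows that over $m+M+1$ steps, the variance of the first coordinate of the displacement, given the initial and final states, has mean at least $d^{-3}M^{-202}$. Given the states at all multiples of $m+M+1$, these displacements are independent. Hence $\sigma(M)^2\ge M^{-204}$.
\end{proof}

\subsection{A first bound on loops}
In this subsection and the next, $f$ refers to a short trial. Call a path $\omega$ ending at $y$ \emph{clear} if $\sum_{x\in\omega}f(x-y)\le H^{-\delta}/2$. If $B$ is thin and $|B|\le H+1$, then for \emph{every} $y\in\ZZ^d$,
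\begin{equation}\label{eq:thin}
\sum_{x\in B}f(x-y)\le2H^{-2\delta}.
\end{equation}
Indeed, if $y_0\in B$ is closest to $y$ in $\ell^1$, then $\varphi(x-y)^2\le\varphi(x-y_0)$ for all $x\in B$.

\begin{lem}\label{lem:weak}
For admissible $H$, the probability that $W[0,H]$ has a loop of length at least $H^{200\delta}$ is at most $H^{-11}$.
\end{lem}

\begin{proof}
Call $t$ \emph{ready} if, given $W[0,t]$, the next $H$ steps avoid $W[0,t]$ with probability at least $H^{-2\delta}$. Suppose $W[0,t]$ is clear. By \eqref{eq:success}, with probability at least $H^{-\delta}/4$ the path $\zeta$ is such that the conditional probability of success is at least $H^{-\delta}/4$. So $t+m$ is ready with probability at least $H^{-63\delta}$. On the event of Proposition~\ref{prop:tree}, all the paths $W[0,t]$ with $t\le H$ are clear by \eqref{eq:thin}. Thus, outside a further event of probability $H^{-20}$, every subinterval of $[0,H]$ of length $G=H^{64\delta}$ contains a ready time.

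If the walk avoids its past after time $t$, it stays strictly deeper in the tree than $W(t)$. So a sequence of $N=\lceil H^{3\delta}\rceil$ increasing stopping times in $[0,H]$, all ready and with nonincreasing depths, occurs with probability at most $(1-H^{-2\delta})^{N-1}$. We apply this to two families of sequences. The first consists of the successive ready times at a given depth. The second starts from the first ready time after a given time, and always moves to the next ready time whose depth is no larger. Except with probability $H^{-20}$, all these sequences have fewer than $N$ terms.

By (iii), the depth changes by at most $n$ in a step. Each move in the second family therefore lowers it by at most $nG$. So the depth never falls more than $\Delta=nG(N+2)$ below an earlier value. During a loop it stays within $\Delta$ of its initial value, and the loop contains at most $(2\Delta+1)N$ ready times. Its length is at most $G((2\Delta+1)N+1)<H^{200\delta}$.
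\end{proof}

\subsection{Proof of (H1) at levels 0 and 1}
Let $L\in\{M_0,M_1\}$ and $H=L^2$, and use the notation of \S\ref{sec:stretch}. Let $\cG$ be the family of paths that are spread and thin. Both $H$ and $M=\lceil H^{200\delta}\rceil$ are admissible, and $M^{204}\le k$. By Lemmas~\ref{lem:reg} and~\ref{lem:weak}, \eqref{eq:spread} and Proposition~\ref{prop:tree}, we have $\PP(W[0,D]\notin\cG)\le H^{-10}$. Since $H^{-63\delta}\ge1/k$ and $m\le k$, it follows from \eqref{eq:success} that a time is open whenever the path up to that time is clear.

We claim that every set $B$ with $|B|\le H$ satisfies
\begin{equation}\label{eq:most}
\sum_{x,y\in B}f(x-y)\le H^{-3\delta}|B|.
\end{equation}
Expand $Q^me^{2bQ}=\sum_i(2b)^iQ^{m+i}/i!$. The terms with $i>15b$ contribute at most $e^{-b}|B|$. In the other terms the walk stays in a set of size at most $H(2d+1)^{16b}$, on which $Q$ has norm at most $d^{-1/5}$ by Lemma~\ref{lem:srw}(d). They contribute at most $d^{-m/5}\exp(2bd^{-1/5})|B|\le H^{-6\delta+o(1)}|B|$. This proves \eqref{eq:most}.

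Apply \eqref{eq:most} to the range of a path. At least half of its vertices are first visited at a time when the path is clear. This gives (S2).

For (S1), suppose $Z$ creeps along $\gamma\in\cG$, and fix $2\le i\le J$. Let $y=Z(\tau_{i-1})$, and let $B_h$ be the set of points of $Z[0,\tau_{i-1}]$ within $\ell^1$ distance $hs$ of $y$. Since $3^s>H$, there is an integer $0\le h\le s+1$ with $|B_{h+1}|\le3|B_h|$. By \eqref{eq:most}, some $z\in B_h$ has $\sum_{x\in B_{h+1}}f(x-z)\le3H^{-3\delta}$. The remaining points of $Z[0,\tau_{i-1}]$ contribute at most $H(d^{-s/5}+H^{-11})$ by \eqref{eq:f}. The points of $\gamma$ contribute at most $2H^{-2\delta}$ by \eqref{eq:thin}. So the first visit of $Z$ to $z$ is an open time. It comes after $\tau_i$, because $y\in\gamma[0,(i-1)w]$ and $|z-y|\le2s^2<k^{1/9}$. Thus every interval $(\tau_i,\tau_{i-1}]$ contains an open time, and Proposition~\ref{prop:crit} gives (H1).\qed

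\subsection{Entering a cone}
It remains to prove the last assertion of Theorem~\ref{thm:base}. Put $r=r_0$ and $H=r^{15}$, which is admissible. Project the walk onto the line spanned by $v$ for the cone $\mathbb H_v$, or onto the first two coordinates for the cone $\mathcal C$.

Let $100s\le\varrho\le r^5$. By Lemma~\ref{lem:chain}(b), from any state the projection of $S^{M_0}$ moves by more than $2\varrho$ in $r^{12}$ steps with probability at least $1/2$. By \eqref{eq:error}, the projection of $W$ reaches distance $\varrho$ within $r^{13}$ steps, except with probability $1/H$. The event $\cN_m$ is invariant under lattice symmetries. So with probability at least $H^{-\delta}/8$, the event $\cN_m$ holds and this distance is first reached, within $r^{13}$ steps, at an angle at most $\pi/4$ from any prescribed direction.

A long trial therefore makes the following \emph{move} possible, with probability at least $H^{-202}$, after any past of length at most $H$. The walk makes at most $s$ arbitrary steps. It then travels until its projection has moved by $\varrho$, and ends within angle $\pi/4$ of the prescribed direction. A move takes at most $2r^{13}$ steps. If it is aimed at a target at distance more than $10\varrho$, it reduces that distance by at least $\varrho/2$.

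Suppose the walk is at height $h\in[10^4s,r^5]$, and put $\varrho=h/100$. From its projected position draw a segment of length $5h$ in direction $v$, or in direction $(2,1)$. Place targets along it at spacing $10\varrho$, and aim at each in turn until within $10\varrho$ of it. The projection stays within $22\varrho$ of the segment, so the height stays above $h/2$. After a bounded number of moves it is at least $2h$.

Finally, height $10^4s$ can be reached from $0$ along a fixed path in the cone of length at most $Cs\sqrt d$. Following this path and then making $C\log r$ moves has probability at least
\[
\exp\big(-Cs\sqrt d\log d-Cs^2\big)\ge q,
\]
because $s\le C\log M_0\le C\sqrt{d\log d}$. It takes fewer than $r^{14}$ steps. This completes the proof of Theorem~\ref{thm:base}.\qed

\section{The induction step}\label{sec:step}

Fix $j\ge1$ and assume (H1) and (H2) at levels $0,\dots,j$. Put $L=M_{j+1}$ and use the notation of \S\ref{sec:stretch}. Note that $d$, $r_j$ and $1/q$ are all $L^{o(1)}$. We pass between $W$ and the finite memory walks using \eqref{eq:error}.

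\subsection{Staying in a cone}
For a given cone, let $\cA(t)$ be the event that the walk stays in it during $[1,t]$ and ends at height at least $t^{1/3}$. Put $T_i=r_i^{15}$.

\begin{lem}\label{lem:cone}
For $T_0\le t\le2T_{j+1}$ we have $\PP(\cA(t))\ge qt^{-C_1}$.
\end{lem}

\begin{proof}
For $t\le2T_1$, use Theorem~\ref{thm:base} and then Lemma~\ref{lem:chain}(d) for $S^{M_0}$. This gives $\PP(\cA(t))\ge qt^{-C_0}/2$. For $1\le i\le j$ and $2T_i<t\le2T_{i+1}$, the event $\cA(T_i)$ ends at height at least $r_i^5$. So the same lemma for $S^{M_i}$ gives $\PP(\cA(t))\ge\PP(\cA(T_i))t^{-C_0}/2$. Inductively $\PP(\cA(T_i))\ge qT_i^{-2C_0}$, which also shows that the error \eqref{eq:error} is negligible at each stage. The lemma follows.
\end{proof}

\begin{lem}\label{lem:H2}
\textup{(H2)} holds at level $j+1$. Moreover, $|\sigma(M_{i+1})^2-\sigma(M_i)^2|\le1/r_{i+1}$ for $1\le i\le j$.
\end{lem}

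\begin{proof}
Run $S^L$ from any state. There is a time $\tau\le2L^2$ at which its first coordinate is maximal or minimal among the remembered vertices. Otherwise the difference between the remembered maximum and minimum, which is at most $L$, would decrease every $L+1$ steps. Take the first such $\tau$. From this position, one of the cones $\mathbb H_{\pm e_1}$ contains no remembered vertex.

For $S^{M_j}$, condition on $\cA(L^4-\tau)$ in this cone. The next $2L$ steps then stay in the cone automatically. The law of the last $L$ of them is within $2^{-\lfloor L/r_j\rfloor}$ of the stationary law $\pi$ of $L$ steps of $S^{M_j}$. Put $p=L^{-4C_1-1}$. By Lemma~\ref{lem:cone}, \eqref{eq:error} and \eqref{eq:fresh}, the law of the state of $S^L$ at time $L^4+2L$ dominates a measure within $o(p)$ of $p\pi$. This holds for every initial state, so $S^L$ is $r_{j+1}$-mixing.

For $1\le i\le j$, compare the second moments of $S^{M_i}$ and $S^{M_{i+1}}$ at time $r_{i+1}^4$. Lemma~\ref{lem:chain}(a) and \eqref{eq:error} give the stated bound. Hence $\sigma(L)^2\ge1/r_1-\sum_{i\ge2}1/r_i\ge1/(2r_1)\ge1/r_{j+1}$.
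\end{proof}

\subsection{Necks}
Put $t_0=r_j^{96}$, $\rho=t_0^3$ and $t_1=t_0^{12}$. These are all $L^{o(1)}$. By Lemma~\ref{lem:cone}, $W[1,t_1]$ stays in any given cone with probability at least $k^{-1/2}$. We apply Lemma~\ref{lem:chain}(c) to $S^{M_j}$, with $r_j^8$ and with $t_0$ in place of $k$. For every set $B$ of at most $2L$ points, it gives
\begin{equation}\label{eq:late}
\PP(W[t_0,L]\text{ meets }B)\le L^{-3},\qquad\PP(W[t_1,L]\text{ comes within $3\rho$ of }B)\le L^{-3}.
\end{equation}

\begin{definition}
A time $t<D$ is a neck of $\gamma$ if the following holds after moving $\gamma(t)$ to the origin and applying a lattice symmetry. The set $\gamma[0,t]$ lies in $\{x_1\le0\}$, and every point of $\gamma(t,D]$ within distance $3\rho$ of $\gamma[0,t]$ lies in the open wedge $V=\{x\in\mathbb R^d:x_1>|x_2|\}$.
\end{definition}

Let $\cG$ be the family of spread paths having $k^5$ necks that are at least $3w$ apart.

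\begin{lem}\label{lem:good}
$\PP(W[0,D]\notin\cG)\le1/L$.
\end{lem}

\begin{proof}
By \eqref{eq:spread}, $W[0,D]$ is spread except with probability $L^{-3}$. By Lemma~\ref{lem:chain}(c) with $k^5$ in place of $k$, we have $\|W(D)\|_\infty>k^{20}$ except with probability $L^{-3}$. In that case, in one of the $2d$ directions, a greedy selection gives $k^7$ record times before $D$ that are at least $3w$ apart.

Fix a direction, say $e_1$. After each selected record time $t$, the walk stays in $W(t)+\mathcal C$ for $t_1\le w$ steps with conditional probability at least $1/k$, by \eqref{eq:fresh}. So the probability of $k^7$ selections with fewer than $k^5$ successes is at most $e^{-k}$. Since $\mathcal C\subseteq V$, a success is a neck unless the walk comes within $3\rho$ of $W[0,t]$ during $[t+t_1,D]$. Until the first such time it has avoided $W[0,t]$. So by \eqref{eq:fresh} and \eqref{eq:late}, this has probability at most $L^{-3}$ for each $t$. Sum over times and directions.
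\end{proof}

Combining \eqref{eq:fresh}, \eqref{eq:late} and Lemma~\ref{lem:good}, we obtain a criterion for openness. Let $\omega$ be a path with at most $2L$ vertices, ending at $y$. Suppose that
\begin{equation}\label{eq:open}
\PP(y+W[1,t_0]\text{ avoids }\omega)\ge k^{-1/2}.
\end{equation}
Then the final time of $\omega$ is open. So is the time two steps earlier, since $d^{-8}(k^{-1/2}-2/L)\ge1/k$.

We will also use an elementary fact. Let $\varrho=\|z-y\|$ and $v=(z-y)/\varrho$. Then
\begin{equation}\label{eq:ball}
\xi\in\mathbb H_v\ \text{ and }\ \|\xi\|^2\le\varrho/\sqrt d\quad\Longrightarrow\quad\|y+\xi-z\|\le\varrho-\tfrac12\,\xi\cdot v .
\end{equation}

\begin{lem}\label{lem:neck}
The family $\cG$ satisfies \textup{(S1)}.
\end{lem}

\begin{proof}
Let $Z$ creep along $\gamma\in\cG$. Let $t\in[iw,(i+1)w)$ be a neck with $1\le i\le J-2$, and use its coordinates. Write $N_\rho$ for the closed $\rho$-neighbourhood of $\gamma[0,t]$ in $\mathbb R^d$. Let $U$ be the union of all closed balls of radius $\rho$ that meet $N_\rho$ and are disjoint from $V$. As $V$ is open and convex,
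\[
N_\rho\setminus V\subseteq U\subseteq N_{3\rho}\setminus V.
\]
So $U$ contains $\gamma[0,t]$ and is disjoint from $\gamma(t,D]$. Let $\tau$ be the first time $Z$ enters $U$, and put $x=Z(\tau)$. Since $3\rho\le k^{1/9}$, we have $\tau\in(\tau_{i+2},\tau_i]$. The only previously visited points of $U$ are those of $\gamma[0,t]$. We show that $\tau$ is open.

Suppose first that $x\notin N_{\rho/2}$. The point $x$ lies in one of the balls forming $U$, with centre $z$ say. The previous position does not, so $\|z-x\|>\rho-1$. Let $v$ be the unit vector from $x$ towards $z$. By \eqref{eq:ball}, a walk from $x$ that stays in $x+\mathbb H_v$ for $t_0$ steps remains in this ball. It is too short to reach $\gamma[0,t]$. So \eqref{eq:open} holds.

Suppose next that $x\in N_{\rho/2}$. Then the previous position lies in $N_\rho\setminus U\subseteq V$, and therefore $x_1=|x_2|$. By reflection we may assume $x_2\ge0$. Append the steps $e_2$ and then $e_1$, reaching $y=x+e_1+e_2$. Consider the points $y+\xi$ with $\xi_2>\xi_1\ge0$ and $\|\xi\|\le t_0$. They lie in $N_\rho\setminus V\subseteq U$, they differ from $y$, and their first coordinate exceeds $x_1\ge0$. So none of them has been visited, and \eqref{eq:open} holds for the extended path.

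Necks at least $3w$ apart give disjoint intervals $(\tau_{i+2},\tau_i]$. This proves (S1).
\end{proof}

\subsection{The capacity estimate}

\begin{lem}\label{lem:cap}
Let $B\subset\ZZ^d$ have at most $2L$ points. Then at least $L^{-1/50}|B|$ points $y\in B$ satisfy $\PP(y+W[1,t_0]\text{ avoids }B)\ge k^{-1/2}$.
\end{lem}

\begin{proof}
We work at level $j-1$. Put $S=S^{M_{j-1}}$, $r=r_{j-1}$ and $R=r^{31}$. From any state, $S$ can be coupled with a copy started from the empty state so that their steps agree after time $r^2$, except with probability $2^{-r}$. The two paths then stay within $2r^2$ of each other. Note that $t_02^{-r}=o(1)$.

Let $\psi(z)$ be the probability that $z+S[0,t_0]$ stays at distance more than $R-3r^2$ from $B$. Let $\mathcal Z$ be the set of $z$ within distance $R$ of $B$ with $\psi(z)\ge1/(8t_0)$.

For $x\in B$, consider the last time in $[0,2t_0]$ at which $x+S$ is within $R$ of $B$. By Lemma~\ref{lem:chain}(c), with $r_j^8$ in place of $k$, this time is at most $t_0$ with probability at least $1/2$. Given that $x+S(i)=z$ with $i\le t_0$, the time $i$ is this last time with probability at most $\psi(z)+2^{-r}$. Hence
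\[
\sum_{i=0}^{t_0}\PP(x+S(i)\in\mathcal Z)\ge\frac14.
\]
Summing over $x\in B$ gives $|\mathcal Z|\ge|B|/(8t_0)$.

Fix $z\in\mathcal Z$. Let $y$ be a nearest point of $B$, and let $v$ be the unit vector from $y$ towards $z$. Then $R-3r^2<\|z-y\|\le R$. Consider the event $\cA(T_{j-1})$ for $\mathbb H_v$. On this event, by \eqref{eq:ball}, $y+S[1,T_{j-1}]$ avoids $B$ and ends within distance $R-5r^2$ of $z$. Couple the continuation with a copy $S'$ started from the empty state. If the coupling succeeds, the continuation stays within $R-3r^2$ of $z+S'$. So it avoids $B$ for $t_0$ further steps with conditional probability at least $\psi(z)-2^{-r}$. By Lemma~\ref{lem:cone} and \eqref{eq:error},
\[
\PP(y+W[1,t_0]\text{ avoids }B)\ge\frac{q\,T_{j-1}^{-C_1}}{20t_0}\ge k^{-1/2}.
\]
Each $y$ arises from at most $(3R)^d\le M_{j-1}^{32C_2d}$ points $z$. This is at most $L^{1/100}$, since $L\ge M_{j-1}^{A\lfloor\epsilon d\rfloor}$. The lemma follows.
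\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Lemma~\ref{lem:H2} gives (H2). Apply Lemma~\ref{lem:cap} to the range of a path as in (S2). It provides at least $L^{1/5-1/50}\ge L^{1/6}$ vertices, and by \eqref{eq:open} the first visit to each is an open time. So (S2) holds. Together with Lemma~\ref{lem:neck}, Proposition~\ref{prop:crit} gives (H1).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

As explained in the introduction, we may assume that $d$ is large. By Theorems~\ref{thm:base} and~\ref{thm:step}, (H1) and (H2) hold at every level.

The probability that $W[0,2M_{j+1}]$ has a loop of length at least $M_j$ is at most $8M_{j+1}^3M_j^{-\beta d}$, which is summable in $j$. If some vertex were visited infinitely often, infinitely many of these events would occur. So $W$ is transient.

By Lemma~\ref{lem:H2}, $\sigma(M_j)$ converges to some $\sigma$ with $\sigma^2\ge1/(2r_1)$. Fix $T$. For large $t$, choose $j$ with $r_j^8\le t<r_{j+1}^8$. By \eqref{eq:error}, the total variation distance between $W$ and $S^{M_j}$ up to time $Tt$ tends to zero as $t\to\infty$. Lemma~\ref{lem:chain}(b) now gives the convergence to $\sigma$ times Brownian motion.\qed

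\appendix
\section{Markov chain and simple random walk estimates}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Chains from any two states can be coupled so that their steps agree after time $ir$, except with probability $2^{-i}$. So the stationary law is unique, and hence invariant under lattice symmetries. A stationary step has mean zero, and the asymptotic covariance is $\sigma^2$ times the identity, with $\sigma^2\le Cr$. For $i\le i'$, the mean of the product of the first coordinates of steps $i$ and $i'$ is $O(2^{-(i'-i)/r})$. It differs from its stationary value by $O(2^{-i'/r})$. Summing gives (a).

For (b), let $\chi$ be the sum of the expectations of all future steps, as a function of the state. Then $\|\chi\|\le Cr$, and $S+\chi$ is a martingale with increments at most $Cr=o(\sigma\sqrt t)$. In any two unit directions, its conditional covariance is a function of the state bounded by $Cr^2$. By mixing, the sum of these covariances over $O(t)$ steps differs from its stationary mean by $O(r^{5/2}\sqrt t)=o(\sigma^2t)$ in $L^2$. The martingale functional central limit theorem applies.

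For (c), cut the walk at the times $t+ik^{11}$ for $0\le i<k$, and at $t'-k^2$. Couple the pieces successively with independent copies started from the empty state. Except with probability $(k+1)2^{-k}$, the steps agree apart from the first $k^2$ steps of each piece. Then $S(t')-S(t)$ is within $k^4$ of $\xi_1+\dots+\xi_k$, where the $\xi_i$ are the displacements of the first $k$ copies. The steps outside $(t,t']$ can be read from $S[0,t]$ and the last copy, which are independent of the $\xi_i$.

By (b), for $i<k$ each coordinate of $\xi_i$ exceeds $4k^4$ in absolute value with probability at least $1/2$. So, except with probability $de^{-ck}$, every coordinate has $k/4$ such terms. Given all absolute values, the signs are independent and fair. By the Littlewood--Offord bound, $\sum\xi_i$ lies in a given cube of side $4k^4$ with probability at most $(C/k)^{d/2}+de^{-ck}$. This proves (c).

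For (d), choose times $r^8=t_1<t_2<\dots<t_N=t$ with ratios in $[2,4]$. The initial height is at least $\sigma\sqrt{t_1}$. Require the walk to stay at height at least $1$, and to be at height at least $\sigma\sqrt{t_i}$ at each time $t_i$. By (b) and superadditivity of the height, each stage succeeds with conditional probability at least $c$. Finally, $N\le\log_2t$ and $\sigma\sqrt t\ge t^{2/5}$.
\end{proof}

\begin{lem}\label{lem:srw}
Let $t\ge0$ and the integer $m\ge1$ be at most $\frac1{10}\sqrt{d\log d}$. Let $\varphi(x)=d^{-|x|/10}$. For all $x,y\in\ZZ^d$:
\begin{enumerate}
\item[(a)] $e^{tQ}(x)\le d^{0.01}(t/2d)^{|x|}\le d^{0.01-0.49|x|}$.
\item[(b)] $Q^me^{tQ}(x)\le d^{0.01-0.24m}$.
\item[(c)] $\sum_ze^{tQ}(z)\varphi(z-y)\le d^{0.01}\exp(2td^{-0.1})$.
\item[(d)] A set of $N$ vertices spans at most $\frac12N\log_2N$ edges, and the restriction of $Q$ to it has $\ell^2$ norm at most $(2\log_2N/d)^{1/2}$.
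\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta=t/2d$. Then
\[
e^{tQ}(x)=\prod_{i=1}^d\sum_{j\ge0}\frac{\theta^{2j+|x_i|}}{j!\,(j+|x_i|)!}\le\theta^{|x|}e^{d\theta^2},
\]
which gives (a), and also $e^{2tQ}(0)\le d^{0.01}$. Pairing opposite steps gives $Q^{2m}(0)\le(2m-1)!!\,(2d)^{-m}\le(m/d)^m$. By Cauchy--Schwarz, $(Q^me^{tQ}(x))^2\le Q^{2m}(0)\,e^{2tQ}(0)$, and (b) follows.

For (c), use (a) and factor over the coordinates. A coordinate with $y_i=0$ contributes at most $1+3\theta d^{-0.1}$. Any other coordinate contributes at most $d^{-0.1}+3\theta\le1$.

Every finite subgraph of $\ZZ^d$ embeds in a hypercube, so the first claim in (d) is the edge-isoperimetric inequality for the hypercube \cite{Harper}. Repeatedly removing a vertex of smallest degree orients the edges with out-degrees at most $\log_2N$. The in-degrees are at most $2d$. Hence the adjacency matrix has norm at most $2\sqrt{2d\log_2N}$.
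\end{proof}

\end{document}
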